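\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ka}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\eps}{\varepsilon}

\title{Height and scaling limit of the critical wetting model\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gaussian wetting model on a planar domain of size $N$, that is, the reversible measure of the sticky reflected Ginzburg--Landau dynamics. For every pinning strength up to and including the critical one, the recentered interface converges to a conformally covariant Liouville field built from critical Gaussian multiplicative chaos. The critical point differs from the wet phase in its logarithmic corrections. With $g=1/2\pi$, the critical interface has height $2\sqrt g\log N-(\frac54+o(1))\sqrt g\log\log N$, whereas the second coefficient is $\frac34$ throughout the wet phase. At the critical point a bulk height variable spends a fraction $N^{-2}(\log N)^{1+o(1)}$ of the time on the wall.
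\end{abstract}

\section{Introduction}

In \cite{FGV} Fattler, Grothaus and Vo\ss hall construct a distorted Brownian motion with sticky reflection, and obtain from it the dynamical wetting model of \cite[Sect.~15]{Fu}. For a finite set $\Lambda\subset\Z^2$, Gaussian interaction and pinning strength $\beta>0$, this is the system
\begin{equation}\label{sde}
d\phi_t(x)=\one_{\{\phi_t(x)>0\}}\big(\Delta\phi_t(x)\,dt+\sqrt2\,dB_t(x)\big)+\tfrac1\beta\one_{\{\phi_t(x)=0\}}\,dt,\qquad x\in\Lambda,
\end{equation}
with $\phi_t=0$ off $\Lambda$ and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. Its reversible measure on $[0,\infty)^\Lambda$ is
\begin{equation}\label{model}
\mu^\beta_\Lambda(d\phi)=\frac1{Z^\beta_\Lambda}e^{-H(\phi)}\prod_{x\in\Lambda}\big(d\phi_x+\beta\,\delta_0(d\phi_x)\big),\qquad H(\phi)=\frac12\sum_{\{x,y\}:\,x\sim y}(\phi_x-\phi_y)^2 .
\end{equation}
They prove that every height variable spends a positive fraction of the time on the wall, and they point to scaling limits as the next goal. The model has a phase transition. With $\Lambda_L=[-L,L]^2\cap\Z^2$, the critical point
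\[
\beta_c=\sup\big\{\beta\ge0:\ |\Lambda_L|^{-1}\log(Z^\beta_{\Lambda_L}/Z^0_{\Lambda_L})\to0\text{ as }L\to\infty\big\}
\]
is positive and finite \cite{CV,BDZ}. For $\beta>\beta_c$ the interface is localized \cite{Ve09}.

The present paper describes the interface at $\beta=\beta_c$, and also for all $\beta<\beta_c$. Put
\[
g=\frac1{2\pi},\qquad Q=2\sqrt g,\qquad \alpha=\frac2{\sqrt g}=2\pi Q,\qquad m_N=Q\log N-\tfrac34\sqrt g\log\log N .
\]
Let $D$ be a bounded Jordan domain, $\CR(x,D)$ its conformal radius, and $D_N=ND\cap\Z^2$. We define a shift $K=K(\beta,N)$, independent of $D$, and prove that under $\mu^\beta_{D_N}$
\begin{equation}\label{intro}
\phi_{\lfloor N\,\cdot\rfloor}-m_N+K\ \Longrightarrow\ \nu_D\qquad\text{for every }\beta\in[0,\beta_c].
\end{equation}
The law $\nu_D$ does not depend on $\beta$. Formally it is $\exp(-\frac12\int|\nabla\Phi|^2-\int e^{-\alpha\Phi})\,d\Phi$ with boundary value $-\infty$. The shift converges if $\beta<\beta_c$, while $K=(\frac12+o(1))\sqrt g\log\log N$ if $\beta=\beta_c$.

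In dimension one the corresponding problem was solved in \cite{DGZ}. There the critical limit, reflecting Brownian motion, differs from the subcritical one. In dimensions $d\ge3$ there is no wet phase \cite{BDZ}; see \cite{GL} for the behavior as $\beta\downarrow0$. In the physical dimension two, the closest results concern $\beta=0$. The leading order $Q\log N$ of the height was found in \cite{BDG}, the probability of staying above the wall was refined in \cite{FLW}, and the extremes of the free field are described in \cite{BL18,BL20,BGL}. We know of no earlier rigorous description of the interface at $\beta_c$; see \cite{Ve06} for a survey. An effective potential of exponential type was predicted in \cite{BHL,FH}. In physics, Liouville theory with infinite boundary values is known as the theory on the pseudosphere \cite{ZZ}.

The proof starts from an integration by parts formula. It writes the mean force exerted by the wall at a site as a contact density times a number $\eta$, the \emph{effective repulsion}. Raising $\beta$ by $d\beta$ then acts like lowering the wall by $d\beta/\eta$, provided that $\eta$ is insensitive to the macroscopic shape of the interface. At the critical point $\eta$ vanishes in infinite volume, so everything depends on its finite size correction. We show that this correction is $(\log N)^{-1+o(1)}$, and that macroscopic perturbations change it by a smaller order.

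The paper is organized as follows. Section~\ref{s2} contains the integration by parts formula and the resulting comparison inequalities. Section~\ref{s3} constructs $\nu_D$. Section~\ref{s4} compares the interface around a contact point with a Bessel process, and Section~\ref{s5} uses this to estimate the effective repulsion. Section~\ref{s6} proves the scaling limit. The main results are:
\begin{enumerate}
\item[(i)] The convergence \eqref{intro} holds for all $\beta\in[0,\beta_c]$, and the mean height is $m_N-K+Q\log\CR(x,D)+c_0+o(1)$ with a constant $c_0$; see Theorem~\ref{main}.
\item[(ii)] At $\beta_c$ the height is $2\sqrt g\log N-(\frac54+o(1))\sqrt g\log\log N$; see Theorems~\ref{theta} and~\ref{main}.
\item[(iii)] The fraction of time that \eqref{sde} spends on the wall at a bulk site is asymptotic to a multiple of $N^{-2}\CR(x,D)^{-2}$. The multiple is constant for $\beta<\beta_c$ and equals $(\log N)^{1+o(1)}$ at $\beta_c$; see Corollary~\ref{occ}.
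\end{enumerate}
These are statements about the equilibrium measure and about time averages. Convergence of the rescaled process is not addressed.

\section{The analytic background}\label{s2}

The constants $c,C$ do not depend on the size parameters or on $\beta\in[0,\beta_c]$. The symbol $\ell_n$ stands for a bound $C\log^Cn$ that may change from line to line. DGFF means the centered Gaussian field with covariance $G_\Lambda=(-\Delta)^{-1}$ and zero boundary values. We write $S_x=\sum_{y\sim x}\phi_y$.

Let $\ka$ be the potential kernel: $\ka(0)=0$, $\Delta\ka=\one_{\{0\}}$ and $\ka(x)=g\log|x|+O(1)$. It equals $\frac14$ at the neighbors of $0$ and changes by at most $\frac14$ along an edge. The ball $B_t=\{\ka<t\}$ has radius of order $e^{2\pi t}$.

For $h:\Lambda\to[0,\infty)$ let $\mu^{\beta,h}_\Lambda$ be \eqref{model} with the additional weight $e^{-\sum h_x\phi_x}$, and let $Z^{\beta,h}_\Lambda$ be its normalization. We use two classical tools.
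\begin{enumerate}
\item[(M)] (FKG and Holley inequalities.) A measure proportional to $e^{-H}\prod_x\lambda_x(d\phi_x)$ is positively associated. It increases stochastically with the boundary values, and when some $\lambda_x$ is multiplied by an increasing function. In particular $\mu^{\beta,h}_\Lambda$ increases in $\Lambda$ and decreases in $\beta$ and $h$. Conditioned on the field off $\Lambda'\subset\Lambda$, it dominates $\mu^{\beta,h}_{\Lambda'}$.
\item[(H)] (Brascamp--Lieb, Harg\'e \cite{Ha}.) If $\mu$ has a log-concave density with respect to a Gaussian measure $\gamma$, then $\mu(\Xi(\phi-\mu\phi))\le\gamma(\Xi(\phi-\gamma\phi))$ for convex $\Xi$. This applies when $\beta=0$.
\end{enumerate}

\subsection{Integration by parts}

Fix $\mu=\mu^{\beta,h}_\Lambda$. For $y\in\Lambda$ let $\mu_y=\mu^{\beta,h}_{\Lambda\setminus\{y\}}$, with covariance $\Cov_y$. Put $u(z)=\mu(\phi_z)$, $u_y(z)=\mu_y(\phi_z)$, $\Sigma(y,z)=\Cov(\phi_y,\phi_z)$ and
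\[
p(y)=Z^{\beta,h}_{\Lambda\setminus\{y\}}/Z^{\beta,h}_\Lambda,\qquad \eta(y)=1-\beta\mu_y(S_y)+\beta h_y,\qquad F(y)=p(y)\eta(y).
\]
Then $\mu(\phi_y=0)=\beta p(y)$. Also $p(y)$ is the $\mu$-mean of $(\beta+\int_0^\infty e^{t(S_y-h_y)-2t^2}dt)^{-1}$. By (M), both $p(y)$ and $\eta(y)$ therefore decrease in $\Lambda$ and increase in $h$.

\begin{proposition}
For $y,z\in\Lambda$ put $\kappa(y,z)=F(y)(u(z)-u_y(z))+\beta p(y)\Cov_y(S_y,\phi_z)$. Then
\begin{align}
-\Delta u(y)&=F(y)-h_y,\label{force}\\
-\Delta_y\Sigma(y,z)&=\one_{\{y=z\}}\mu(\phi_z>0)-\kappa(y,z),\label{kill}\\
\partial_\beta u(z)&=-\sum_{y\in\Lambda}p(y)\big(u(z)-u_y(z)\big).\label{dbeta}
\end{align}
\end{proposition}

\begin{proof}
Integrate by parts in $\phi_y\in(0,\infty)$ and add the contribution of the atom at zero. For smooth $\Xi$ of polynomial growth this gives
\[
\mu\big((\Delta\phi_y-h_y)\Xi\big)=-\mu\big(\one_{\{\phi_y>0\}}\partial_y\Xi\big)-p(y)\,\mu_y\big((1-\beta S_y+\beta h_y)\Xi\big).
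\]
Choose $\Xi=1$ and $\Xi=\phi_z-u(z)$. Formula \eqref{dbeta} follows by differentiating \eqref{model}.
\end{proof}

We denote by $\pi^{\beta,h}_n=\mu^{\beta,h}_{B_n\setminus\{0\}}$ the measure pinned at the origin. The next bound goes back to \cite{DMRR}.

\begin{lemma}\label{pin}
$\pi^{\beta,h}_n(\phi_x)\le C\ka(x)$ for all $n,\beta,h,x$.
\end{lemma}

\begin{proof}
By (M) we may take $\beta=0$, $h=0$ and boundary values $b\,\ka$. Without the wall, this field is Gaussian with mean $b\,\ka$ and variance at most $2\ka$. For large $b$ we have $\sum_{x\ne0}e^{-b^2\ka(x)/4}\le\frac12$, so it is nonnegative with probability at least $\frac12$.
\end{proof}

Hence $\pi^\beta_n$ increases to a measure $\pi^\beta_\infty$. For $n\le\infty$ we define
\begin{equation}\label{defK}
\eta_n(\beta)=1-\beta\,\pi^\beta_n(S_0),\qquad K_n(\beta)=\int_0^\beta\frac{d\beta'}{\eta_n(\beta')}.
\end{equation}
The number $\eta_n$ decreases in $n$. By (M) and Lemma~\ref{pin},
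\begin{equation}\label{lip}
\eta_n(\beta)\ge1-C\beta,\qquad 1-\eta_n(\beta')\le\frac{\beta'}\beta\big(1-\eta_n(\beta)\big)\quad\text{for }\beta'\ge\beta>0.
\end{equation}

\subsection{Comparison inequalities}

\begin{proposition}\label{sharp}
For $0<\beta<\beta_c$ we have $\eta_\infty(\beta)\ge c\,\beta\log(\beta_c/\beta)$.
\end{proposition}

\begin{proof}
Let $\Lambda=\Lambda_L$, $h\equiv\eps\le\frac12$ and $f(\beta,\eps)=|\Lambda|^{-1}\log(Z^{\beta,\eps}_\Lambda/Z^0_\Lambda)$. In this proof $o(1)$ refers to $L\to\infty$. We first show
\begin{equation}\label{cost}
f(\beta,\eps)\ge f(0,\eps)\ge-C\eps\log(1/\eps)-o(1).
\end{equation}
Let $b=C'\log(1/\eps)$ and let $\Pp$ be the DGFF in $\Lambda$. A shift by $b$ gives
\[
Z^{0,\eps}_\Lambda/Z^0_\Lambda\ge e^{-2b\eps|\Lambda|}\,\Pp(\|\phi-b\|_\infty\le b)\ge e^{-2b\eps|\Lambda|-Cb^2L}\,\Pp(\|\phi\|_\infty\le b).
\]
Inserting the factor $e^{-\eps\sum\phi_x^2/2}\le1$ turns $\Pp$ into a massive field, at the cost of a factor at least $e^{-C|\Lambda|\eps\log(1/\eps)}$. The massive field has variances at most $C\log(1/\eps)$. By \v Sid\'ak's inequality it stays in $[-b,b]$ with probability at least $e^{-\eps|\Lambda|}$ if $C'$ is large. This proves \eqref{cost}.

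Fix $\beta<\beta'<\beta_c$ and put $\varrho=|\Lambda|^{-1}\sum_y\beta p(y)$. Jensen's inequality under $\mu^{\beta,\eps}_\Lambda$ gives
\[
o(1)=f(\beta',0)\ge f(\beta,\eps)-\eps\,\partial_\eps f(\beta,\eps)+\varrho\log(\beta'/\beta).
\]
The integral of $\eps^{-2}(\eps\partial_\eps f-f)=\partial_\eps(f/\eps)$ over $[\eps_0^2,\eps_0]$ is at most $C\log(1/\eps_0)+o(1)$, by \eqref{cost} and $f(\beta,\eps_0)\le f(\beta,0)=o(1)$. So for large $L$ there is $\eps\in[\eps_0^2,\eps_0]$ with $\varrho\log(\beta'/\beta)\le C\eps$, where $C$ is an absolute constant.

Summing \eqref{force} over $\Lambda$ gives $\sum_yp(y)\eta(y)\ge\eps|\Lambda|$. Let $\eta^*$ be the value of $\eta(0)$ in $B_n$ with $h\equiv\eps_0$. Then $\eta(y)\le\eta^*$ whenever $y+B_n\subset\Lambda$. The other $O(L)$ sites contribute $O(1)$ each. Thus $\eps\le\eta^*_+\varrho/\beta+o(1)$, and so $\eta^*\ge c\beta\log(\beta'/\beta)$. Let $\eps_0\downarrow0$, $n\to\infty$ and $\beta'\uparrow\beta_c$.
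\end{proof}

\begin{theorem}\label{comp}
Let $\beta\le\beta_c$ and $h\ge0$. Then $F$ is nonnegative and decreases in $\Lambda$, $\kappa\ge0$, and $0\le\Sigma\le G_\Lambda$. If $\Lambda\subset y+B_n$ for all $y\in\Lambda$, then
\begin{equation}\label{low}
\mu^{0,h}_\Lambda(\phi_z)-K_n(\beta)\le\mu^{\beta,h}_\Lambda(\phi_z)\le\mu^{0,h}_\Lambda(\phi_z).
\end{equation}
\end{theorem}

\begin{proof}
We have $\eta(y)\ge\eta_n\ge0$, by Proposition~\ref{sharp} and, at $\beta_c$, by continuity of $\eta_n$. The claims on $F$ and $\kappa$ follow from (M), and then \eqref{kill} gives $\Sigma\le G_\Lambda$. Summing \eqref{kill} over $y\in\Lambda$ gives $\sum_y\kappa(y,z)\le1$. Hence \eqref{dbeta} yields $0\le-\partial_\beta u(z)\le1/\eta_n$.
\end{proof}

\section{The associated Liouville field}\label{s3}

Let $V$ be a bounded Jordan domain and $\Psi_V$ the continuum free field with covariance $(-\Delta)^{-1}$ on $V$. Let $\Psi_{V,\eps}$ be its circle averages. The critical chaos is the limit in probability
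\[
M[\Psi_V]=c_*\lim_{\eps\downarrow0}\sqrt{\log(1/\eps)}\;\eps^2e^{-\alpha\Psi_{V,\eps}(x)}\,dx .
\]
For continuous $\psi$ put $M[\Psi_V+\psi]=e^{-\alpha\psi}M[\Psi_V]$. We use the following facts \cite{DRSV,Po,BL20}. The chaos a.s.\ does not charge a given Lebesgue null set. Its mass on a nonempty open set has negative moments of all orders. For a conformal map $\varphi$ and $\varphi^*\Phi=\Phi\circ\varphi-Q\log|\varphi'|$ we have $M[\varphi^*\Phi](A)=M[\Phi](\varphi(A))$.

A \emph{cylinder function} is a bounded continuous function of finitely many $\langle\Phi,f_i\rangle$ with $0\le f_i\in C_c^\infty$. It is \emph{increasing} if it is nondecreasing in these variables. Increasing cylinder functions determine a law.

Let $\Psi^N$ be the DGFF in $V^N=\{x\in\Z^2:\operatorname{dist}_\infty(x/N,V^c)>1/N\}$. By \cite[Theorem~2.3]{BGL}, which builds on \cite{BL18,BL20}, the field $\Psi^N$ and the point process of its values near $-m_N$ converge jointly. The limit is $\Psi_V$ together with a cluster process, whose cluster minima are Poisson with intensity proportional to $M[\Psi_V](dx)\otimes e^{\alpha t}dt$. (The fields in these papers are twice ours.) So we can fix $c_*$ such that the following holds. Let $U\Subset V$ be a piecewise smooth Jordan domain and let $\psi_N(\lfloor N\cdot\rfloor)\to\psi$ uniformly near $\overline U$, with $\psi$ continuous. Then, for cylinder functions $\Xi$,
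\begin{equation}\label{BL}
\E\big[\Xi(\Psi^N_{\lfloor N\cdot\rfloor});\ \Psi^N+m_N+\psi_N\ge0\text{ on }U_N\big]\longrightarrow\E\big[\Xi(\Psi_V)\,e^{-M[\Psi_V+\psi](U)}\big].
\end{equation}
We denote by $\gamma^\psi_{V,U}$ the law of $\Psi_V+\psi$ reweighted by $e^{-M[\Psi_V+\psi](U)}$.

\begin{lemma}\label{height}
If $r\ge2$ and $x+\Lambda_r\subset\Lambda\subset x+\Lambda_R$, then
\begin{equation}\label{hw}
m_r-C-Cr^2\|h\|_\infty\le\mu^{0,h}_\Lambda(\phi_x)\le m_R+C .
\end{equation}
\end{lemma}

\begin{proof}
By (M) and $\Sigma\le G$ it suffices to show that $\mathsf u(r)=\mu^0_{\Lambda_r}(\phi_0)$ equals $m_r+O(1)$.

By (M), $\mathsf u(r)$ is at most the mean of the average over $\Lambda_r$ of the field in $\Lambda_{2r}$ with a wall and boundary value $m_{2r}+C$. Without the wall, this field is nonnegative with probability at least $\frac12$, by tightness of the centered maximum \cite{BZ}. Its average has bounded variance. This gives the upper bound.

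For the lower bound let $V=(-2,2)^2$, $U=(-1,1)^2$ and $\Omega_s=\{\Psi^r\ge s-m_r\text{ on }U_r\}$. The function $J_r(s)=-\log\Pp(\Omega_s)$ is convex by Pr\'ekopa's theorem. By \eqref{BL} it converges to $-\log\E\exp(-e^{\alpha s}M[\Psi_V](U))$, which grows superlinearly because all negative moments are finite. Integration by parts gives
\[
E_r(s):=\E[\Psi^r_0\mid\Omega_s]=\sum_{x\in U_r}G_{V^r}(0,x)q_x,\qquad q_x\ge0,\quad\sum_xq_x=J_r'(s).
\]
As $G_{V^r}(0,\cdot)\ge c$ on $U_r$, we get $\liminf_rE_r(s)\to\infty$ as $s\to\infty$.

Let $\phi$ have law $\mu^0_{\Lambda_{4r}}$ and let $\mathfrak h$ be its harmonic extension into $V^r$. By (M), $E_r$ is increasing, $\E\mathfrak h\ge\mathsf u(r)$, and
\[
\mathsf u(4r)\ge\E\mathfrak h(0)+\E\big[E_r\big(m_r-\max\nolimits_{U_r}\mathfrak h\big)\big].
\]
Suppose that $\mathsf u(4r)\le\mathsf u(r)+Q\log4+1$. Harnack's inequality for $\E\mathfrak h-\mathsf u(r)$, together with (H) and the mean value property, shows that $\max_{U_r}\mathfrak h\le\mathsf u(r)+C$ with probability at least $\frac12$. Hence $E_r(m_r-\mathsf u(r)-C)\le C$, which forces $m_r-\mathsf u(r)\le C'$ for large $r$. So $d(r)=m_r-\mathsf u(r)$ satisfies $d(4r)\le\max\{d(r)-1,\,C'+Q\log4\}$. It is therefore bounded above along powers of $4$, and then for all $r$ by monotonicity of $\mathsf u$.
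\end{proof}

The next proof squeezes $D$ between conformal images of one domain, as in the uniqueness theory of large solutions of elliptic equations \cite{LN}.

\begin{theorem}\label{liou}
For every bounded Jordan domain $D$ there is a unique law $\nu_D$ on $H^{-3}_{\rm loc}(D)$ with
\begin{equation}\label{nu}
\nu_D(\Xi)=\lim_{U\uparrow D}\ \lim_{b\to\infty}\gamma^{-b}_{D,U}(\Xi)\qquad\text{for all increasing cylinder functions }\Xi .
\end{equation}
For conformal $\varphi:D'\to D$, the image of $\nu_D$ under $\varphi^*$ is $\nu_{D'}$. The mean of $\nu_D$ is $Q\log\CR(\cdot,D)+c_0$ for a constant $c_0$. Under $\mu^0_{D_N}$, the field $\phi_{\lfloor N\cdot\rfloor}-m_N$ converges in law to $\nu_D$.
\end{theorem}

\begin{proof}
By \eqref{hw} and (H), the variables $\langle\phi_{\lfloor N\cdot\rfloor}-m_N,f\rangle$ have bounded means and uniform Gaussian tails on the scale $\|f\|_\infty$, for $f$ supported in a given compact set. This gives tightness. Let $\nu'$ be a limit point and $\Xi$ an increasing cylinder function.

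Put $\underline\gamma_{V,U}(\Xi)=\inf_\psi\gamma^\psi_{V,U}(\Xi)$, where $\psi$ runs over the harmonic functions on $V$. This quantity is covariant under $\varphi^*$. By Runge's theorem it suffices to use harmonic polynomials. For these, \eqref{BL} shows that $\gamma^\psi_{V,U}$ is the limit of the lattice field with boundary values $m_N+\psi$ and a wall on $U_N$. By (M), $\underline\gamma_{V,U}(\Xi)$ thus equals $\lim_b\gamma^{-b}_{V,U}(\Xi)$ and increases in $U$. Moreover,
\[
\nu'(\Xi)\le\underline\gamma_{V,U}(\Xi)\quad\text{if }D\Subset U,\qquad\qquad\nu'(\Xi)\ge\underline\gamma_{V,U}(\Xi)\quad\text{if }V\Subset D .
\]
The first inequality holds because a field with a wall on $U_N$ is nonnegative around $D_N$. For the second, condition on the field off $V^N$ and remove the wall from $V^N\setminus U_N$, which lowers the field. The harmonic extension into $V^N$ minus $m_N$ is locally bounded in $L^1$, by \eqref{hw} and (H). So it is tight for locally uniform convergence, and \eqref{BL} applies along a subsequence.

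Let $\varphi$ map the unit disc $\mathbb D$ conformally onto $D$, and put $\Gamma(\Xi)=\lim_{r\uparrow1}\underline\gamma_{\mathbb D,r\mathbb D}(\Xi)$. Apply the second inequality with $V=\varphi(r'\mathbb D)$ and let $r'\uparrow1$. This gives $\nu'(\Xi\circ\varphi^*)\ge\Gamma(\Xi)$. Next choose Jordan domains $V\Supset D$ decreasing to $\overline D$. By Carath\'eodory's theorem their Riemann maps, suitably normalized, converge to $\varphi$. The first inequality then gives $\nu'(\Xi\circ\varphi^*)\le\Gamma(\Xi)$.

Thus $\nu'(\Xi\circ\varphi^*)=\Gamma(\Xi)$ for every $\nu'$, $D$ and $\varphi$. This proves convergence, \eqref{nu} and covariance. The mean of $\nu_{\mathbb D}$ minus $Q\log\CR(\cdot,\mathbb D)$ is a M\"obius invariant distribution, hence a constant.
\end{proof}

\section{Analysis of the pinned interface by radial averages}\label{s4}

For $t\ge0$, $\sigma_t=\Delta(\ka-t)_+$ is a probability vector supported on $\{|\ka-t|\le\frac14\}$. For a function $w$ on $\Z^2$ put $\bar w(t)=\sum_x\sigma_t(x)w(x)$. Summation by parts gives
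\begin{equation}\label{avg}
\bar w(t)=w(0)+\sum_x(t-\ka(x))_+\,\Delta w(x).
\end{equation}
We define
\[
X_t=\sum_x\sigma_t(x)\phi_x,\qquad Y_t=(X_t-\alpha t)_+,\qquad\mathcal F_k=\sigma(\phi_x:x\in B_{k+1}).
\]
Under the pinned measures $S_0=4X_{1/4}$. By Theorem~\ref{comp}, the difference of the means of $\pi^{\beta,h}_{2n}$ and $\pi^{\beta,h}_n$ is subharmonic in $B_n\setminus\{0\}$. Its average is therefore convex, and
\begin{equation}\label{convex}
(\pi^{\beta,h}_{2n}-\pi^{\beta,h}_n)(X_j)\le\frac{4j}n\,(\pi^{\beta,h}_{2n}-\pi^{\beta,h}_n)(X_{n/4}),\qquad j\le n/4,\quad\beta\le\beta_c .
\end{equation}

Put $I_n=[n/4,n/2]$, $\eps_n=n^{-3/2}\log^3n$, and $h_v=v\eps_n\int_{I_n}\sigma_t\,dt$ for $v\in[0,1]$. Let $\rho_{n',v}(t)$ be the mean of $R_t$, where $R$ is a three-dimensional Bessel bridge from $0$ to $0$ of length $n'$, reweighted by $\exp(-v\eps_n\int_{I_n}R)$. Then $\rho_{n',v}(t)\le\rho_{n',0}(t)=c\sqrt{t(n'-t)/n'}$.

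\begin{lemma}\label{bessel}
The following hold for large $n$ and $k$.
\begin{enumerate}
\item[(i)] Let $n'\in[n-\log n,2n]$, $v\in[0,1]$ and $t\in I_n$. Under $\pi^{0,h_v}_{n'}$, with probability at least $1-n^{-50}$,
\[
\big|\E[X_t\mid\mathcal F_{\sqrt n}]-\alpha t-\rho_{n',v}(t)\big|\le\ell_n .
\]
The same bound holds for $\E X_t$. Moreover $|\rho_{2n,1}(n/4)-\rho_{n,1}(n/4)|\le1$.
\item[(ii)] Under $\pi^0_\infty$ we have $|\E X_k-\alpha k|\le C\sqrt k$. The finite-dimensional distributions and moments of $(X_{kt}-\alpha kt)/\sqrt k$ converge to those of the three-dimensional Bessel process. With probability at least $1-k^{-50}$,
\[
\big|\E[Y_{2k}^2\mid\mathcal F_k]-Y_k^2-3k\big|\le\sqrt k\,\ell_k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=n'-3\log n'$ in case (i) and $T=k^2$ in case (ii).

\emph{Step 1: an exact radial decomposition.} We use a version of the concentric decomposition of \cite{BL18} on the cable system \cite{Lu}. Replace each edge by a unit interval. Extend $\ka$ linearly and $\phi$ by independent Brownian bridges. Put $W_t=\sum_e|\nabla\ka(e)|\,\phi(z_e)$, where $e$ runs over the edges containing a point $z_e$ with $\ka(z_e)=t$. The weights sum to one, and $W_t-X_t$ is centered Gaussian with variance at most one. We let $h_v$ act through the weight $\exp(-v\eps_n\int_{I_n}W)$. This gives the same law on the lattice and moves the bridges by less than one.

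Put $\tilde\phi=\phi-W_{\ka}$ and $Z_t=W_t-\alpha t$. For $j\in[0,T)$ and $f\in H^1_0(j,T)$, adding $f\circ\ka$ to $\phi$ adds $f$ to $W$ and leaves $\tilde\phi$ unchanged. The function $f\circ\ka$ has Dirichlet energy $\int f'^2$, and its Dirichlet product with $\phi$ is $\int f'\,dW$. Let $\mathcal H_j$ be generated by $\tilde\phi$ and $(W_t)_{t\notin(j,T)}$. Given $\mathcal H_j$, the path $Z$ on $[j,T]$ is therefore a Brownian bridge, reweighted as above and conditioned on
\[
Z_{\ka(x)}\ge-\tilde\phi_x-\alpha\ka(x)\qquad\text{for all }x\in\Z^2\text{ with }j<\ka(x)<T .
\]

\emph{Step 2: the obstacle.} We claim that for $\ell=C\log T$, with probability at least $1-T^{-400}$,
\begin{equation}\label{good}
\min_{[0,T]}Z\ge-\ell\qquad\text{and}\qquad-\tilde\phi_x-\alpha\ka(x)\le\ell\quad\text{for all }x\in B_T .
\end{equation}
For the first bound on an interval $[i,i+1]$ with $i\ge2$, use (M) to pass to the measure in the annulus $B_{i+2}\setminus B_{i-1}$. There $\E Z_t\ge-C\log T$ by \eqref{hw}, and by (H) the supremum of $|Z-\E Z|$ has Gaussian tails on the scale $1$. For $t\le2$ use $X_t\ge0$.

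For the second bound let $w=\E\phi$ and $T'=T+\log T$. By \eqref{force},
\[
w=\Delta w(0)\,\ka-\sum_{y\in B_{T'}\setminus\{0\}}(F(y)-h_y)\,\ka(\cdot-y)+w_0,
\]
with $w_0$ harmonic in $B_{T'}$. The total force is bounded. Indeed $\sum h_y\le1$, and \eqref{avg} gives $\sum(F-h)=\Delta w(0)-\bar w'(T')$. Here $\Delta w(0)\le C$ by Lemma~\ref{pin}. In case (ii), $\bar w$ is concave and nonnegative, so $\bar w'\ge0$. In case (i), $\bar w$ is concave on $[T',n']$, and \eqref{hw} gives $\bar w(T'+\log T)-\bar w(T')\ge-C\log T$, so $\bar w'(T')\ge-C$. It follows that $|w_0|\le CT$ on $B_{T'}$, so $w_0$ has bounded oscillation on $B_{T+1}$.

By \eqref{avg}, the $\sigma_t$-average of $\ka(\cdot-y)$ is $\max\{t,\ka(y)\}$. We also have $\ka(x-y)\le\max\{\ka(x),\ka(y)\}+C$. Finally, $\sum_yh_y\ka(x-y)$ is a $1$-Lipschitz function of $\ka(x)$. Together these facts give $\E\tilde\phi_x\ge w(x)-\bar w(\ka(x))-1\ge-C$ on $B_T$.

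For the free field pinned at $0$, the variance of $\tilde\phi_x$ is $\ka(x)$. By (H), the second bound in \eqref{good} thus fails at $x$ with probability at most $Ce^{-\alpha\ell-\alpha^2\ka(x)/2}$. Since $\alpha^2/2=4\pi$ and $\sum_{B_T}e^{-4\pi\ka}\le CT$, the claim follows.

\emph{Step 3: comparison with Bessel bridges.} Outside an $\mathcal H_j$-measurable event of probability $T^{-200}$, conditioning additionally on $Z\ge-\ell$ changes the law of $Z$ by at most $T^{-200}$ in total variation. After this conditioning the obstacle lies between $-\ell$ and $\ell$. Brownian bridges are monotone in the obstacle and in the end points. Hence
\begin{equation}\label{sand}
R-\ell\ \preceq\ Z\ \preceq\ R+\ell\qquad\text{on }[j,T],
\end{equation}
where $R$ is the reweighted Bessel bridge from $(Z_j)_+$ to $(Z_T)_+$. By Lemma~\ref{pin} and (H) we have $\|Z_t\|_q\le C_qT$ for all $q$. So the exceptional events do not affect the expectations below, nor the passage from $\mathcal H_{j}$ to $\mathcal F_{j-1}\subset\mathcal H_{j}$.

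\emph{Proof of (i).} With overwhelming probability $Z_T\le\ell_n$, by \eqref{hw} and (H). Then \eqref{sand} with $j=0$ gives $Z_{\sqrt n+1}\le n^{1/4}\ell_n$. Now apply \eqref{sand} with $j=\sqrt n+1$. The Bessel transition density is proportional to
\[
s^{-3/2}z^2e^{-(y^2+z^2)/2s}\,\frac{\sinh(yz/s)}{yz/s}.
\]
Move the end points of $R$ to $(0,0)$ and $(n',0)$. On the event $\{\max R\le\sqrt n\log n\}$, whose complement is negligible, this changes the density of $R|_{I_n}$ by a factor $1+O(\ell_n/\sqrt n)$. So the mean changes by at most $\ell_n$.

For the last assertion, rescale so that $\eps_n$ becomes $1$. Then $I_n$ has length $s=\frac14\log^2n$. For $n'\in\{n,2n\}$ the density of $R$ at the left end of $I_n$ is proportional to $f_1\cdot e^{-sA}f_2$. Here $A=-\frac12\partial_y^2+y$ is the Dirichlet Airy operator on $(0,\infty)$, and $f_i(y)=ye^{-y^2/2s_i}$ with $s_i\asymp s$. Only $f_2$ depends on $n'$. The $L^2$ norms of $f_i$ and $yf_i$ are at most $\ell_n$, and the scalar products of $f_i$ with the ground state are at least $c$. By the spectral gap of $A$, the two means differ by at most $\sqrt n\,\ell_ne^{-c\log^2n}$.

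\emph{Proof of (ii).} Part (i) gives $\pi^0_{4k}(X_k)=\alpha k+O(\sqrt k)$. With \eqref{convex} it gives $(\pi^0_{2n}-\pi^0_n)(X_k)\le Ck/\sqrt n$ for $n\ge4k$. Summing over dyadic $n$ proves the first claim. By (H) we conclude that, with overwhelming probability, $Z_T\le k\ell_k$, $|Z_k|\le\sqrt k\ell_k$ and $|Z_{k+1}-Z_k|\le\ell_k$. The last bound uses $0\le\bar w'\le C$. A Bessel bridge is the modulus of a three-dimensional Brownian bridge with a random end point on a sphere. Up to times of order $k$, the far end point displaces this bridge by only $O(\ell_k)$. The remaining claims now follow from \eqref{sand} with $j=0$ and $j=k+1$.
\end{proof}

\section{The effective repulsion}\label{s5}

We put $\delta_n(j)=\pi^\beta_\infty(X_j)-\pi^\beta_n(X_j)\ge0$, so that $\eta_n-\eta_\infty=4\beta\,\delta_n(\frac14)$.

We shall use the following observation three times. Let $\mu$ be one of our measures pinned at $0$, on a domain containing $B_k\setminus\{0\}$, and let $k\ge j+1$. By (M), the $\mathcal F_k$-measurable variable
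\[
\Theta=\mu\big(X_j\mid\phi\text{ off }B_k\big)-\pi^{\beta,h}_k(X_j)
\]
is \emph{nonnegative}. If $h=0$ on $B_k$, then $\mu(\Theta)\le\delta_k(j)$. For $\Xi$ depending only on the field off $B_k$,
\begin{equation}\label{oneside}
\Cov(X_j,\Xi)=\mu\big(\Theta\cdot(\mu(\Xi\mid\mathcal F_k)-\mu(\Xi))\big).
\end{equation}
An upper bound for this covariance thus needs only an upper bound for $\mu(\Xi\mid\mathcal F_k)$ and a lower bound for $\mu(\Xi)$.

\subsection{Upper bounds}

\begin{condition}\label{cond}
We have $\beta\le\beta_c$ and $K_n(\beta)\le C\log n$ for all $n\ge2$.
\end{condition}

This holds for $\beta=0$. Theorem~\ref{theta} will show that it holds uniformly in $\beta\le\beta_c$.

\begin{lemma}\label{resp}
Assume Condition~\ref{cond}, and fix $C_1$. Let $\frac14\le j\le\frac14\sqrt n$ and $t\in I_n$. Let $\mu$ be either
\begin{enumerate}
\item[(a)] $\pi^{\beta,h_v}_{2n}$ with $v\in[0,1]$, or
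\item[(b)] $\mu^{\beta,h}_{\Lambda\setminus\{0\}}$ with $B_{n-C_1}\subset\Lambda\subset B_{n+C_1}$ and $0\le h\le n^{1/4}e^{-4\pi n}$.
\end{enumerate}
Then $\Cov(X_j,X_t)\le\ell_n\,\delta_{\sqrt n}(j)+n^{-10}$ for large $n$.
\end{lemma}

\begin{proof}
Use \eqref{oneside} with $k=\sqrt n$. In case (a), (M) bounds $\mu(X_t\mid\mathcal F_k)$ by the same conditional mean for $\beta=0$. The latter is an increasing function of the field, and $\mu\preceq\pi^{0,h_v}_{2n}$. By Lemma~\ref{bessel}(i), with $\mu$-probability at least $1-n^{-50}$,
\[
\mu(X_t\mid\mathcal F_k)\le\alpha t+\rho_{2n,v}(t)+\ell_n .
\]
By \eqref{low} and the same lemma, $\mu(X_t)\ge\alpha t+\rho_{2n,v}(t)-\ell_n$. This proves the claim.

In case (b), compare from above with $\pi^0_{n+C_1}$ and from below with $\pi^{\beta,h}_{n-\log n}$. Since $\Sigma\le G$, the field $h$ changes the mean of $X_t$ under the latter measure by at most $1$. It changes $\pi^\beta_k(X_j)$ by at most $e^{-n}$. Finally, $\rho_{n+C_1,0}(t)$ and $\rho_{n-\log n,0}(t)$ differ by at most $1$.
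\end{proof}

\begin{proposition}\label{upper}
Under Condition~\ref{cond}, for $j\ge\frac14$ and $n\ge2$,
\[
\delta_n(j)\le Cjn^{-1/2}\ \ (n\ge4j),\qquad\delta_n(j)\le\ell_n\,jn^{-3/4}\ \ (n\ge16j^2),\qquad\delta_n(\tfrac14)\le n^{-1+o(1)} .
\]
\end{proposition}

\begin{proof}
For bounded $n$ use Lemma~\ref{pin}. By \eqref{convex}, \eqref{low} and Lemma~\ref{bessel}(i) we have $\delta_n-\delta_{2n}\le Cjn^{-1/2}$. Dyadic summation gives the first bound. Now let $n\ge16j^2$. Since $\pi^\beta_n\succeq\pi^{\beta,h_1}_n$,
\[
\delta_n(j)-\delta_{2n}(j)\le\big(\pi^\beta_{2n}-\pi^{\beta,h_1}_{2n}\big)(X_j)+\big(\pi^{\beta,h_1}_{2n}-\pi^{\beta,h_1}_n\big)(X_j).
\]
The first term equals $\eps_n\int_0^1\int_{I_n}\Cov(X_j,X_t)\,dt\,dv$, with covariances under $\pi^{\beta,h_v}_{2n}$. Lemma~\ref{resp}(a) applies to it. The second term is at most $\ell_nj/n$, by \eqref{convex}, \eqref{low} and both assertions of Lemma~\ref{bessel}(i). Summing dyadically, we obtain
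\[
\delta_n(j)\le\ell_n\big(n^{-1/2}\delta_{\sqrt n}(j)+j/n\big).
\]
This improves a decay exponent $s<1$ to $(1+s)/2$. Start from $s=\frac12$ and iterate.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{cov}
There is $k_0$ such that, under $\pi^0_\infty$, $\Cov(S_0,Y_k^2)\ge c$ for all $k=2^ik_0$, $i\ge0$.
\end{proposition}

\begin{proof}
Let $j$ be large, $k_0=8j$ and $\Gamma_k=\Cov(X_j,Y_k^2)$. By Lemma~\ref{bessel}(ii), $j^{-3/2}\Gamma_{k_0}$ converges as $j\to\infty$ to $\Cov(R_1,R_8^2)=\Cov(R_1,R_1^2)>0$, where $R$ is the Bessel process. Apply \eqref{oneside} in $B_{k-1}$ to $\Xi=Y_{2k}^2-Y_k^2-3k$. With Lemma~\ref{bessel}(ii) this gives
\[
|\Gamma_{2k}-\Gamma_k|\le\sqrt k\,\ell_k\,\delta_{k-1}(j)+k^{-10}.
\]
By Proposition~\ref{upper} for $\beta=0$, the sum of these bounds over $k=2^ik_0$ is at most $j\ell_j$. So we can fix $j$ such that $\Gamma_k\ge1$ for all these $k$.

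For $x\ne0$, the function $S_x\mapsto\E[\phi_x\mid S_x]$ has derivative $\operatorname{Var}(\phi_x\mid S_x)\ge c$ on $[0,\infty)$. By positive association, for $x\in B_{j+1}\setminus\{0\}$ and $y\sim x$,
\[
\Cov(\phi_x,Y_k^2)\ge c\Cov(S_x,Y_k^2)\ge c\Cov(\phi_y,Y_k^2).
\]
Iterating along paths gives $\Cov(S_0,Y_k^2)\ge c(j)\Gamma_k$.
\end{proof}

\begin{proposition}\label{sumrule}
Let $A=\{y\ne0:\phi_y=0\}$. As $\beta\uparrow\beta_c$,
\[
\eta_\infty(\beta)\sim\alpha(\beta_c-\beta)\qquad\text{and}\qquad\pi^\beta_\infty(A=\varnothing)=(\beta_c-\beta)^{o(1)} .
\]
Moreover $\eta_\infty(\beta)\ge\alpha(\beta_c-\beta)$ for all $\beta<\beta_c$. Given $A$, the measure $\pi^\beta_\infty$ equals $\pi_A:=\lim_n\mu^0_{B_n\setminus(A\cup\{0\})}$.
\end{proposition}

\begin{proof}
Let $0<\beta<\beta_c$. Let $w$, $p(y)$, $\eta(y)$ and $F(y)$ be the limits of these quantities for $\pi^\beta_n$. Put $s=\pi^\beta_\infty(S_0)$ and $\chi=\sum_{y\neq0}p(y)$. By \eqref{avg}, $\bar w$ is concave and $\bar w'(t)=s-\sum_{B_t\setminus\{0\}}F$. By \eqref{lip} and Proposition~\ref{sharp}, $K_\infty(\beta)<\infty$. So \eqref{low} and Lemma~\ref{bessel}(ii) give $\bar w(t)/t\to\alpha$ and $\bar w(t)\le\alpha t+C\sqrt t$. Hence
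\[
\sum_{y\ne0}F(y)=s-\alpha,\qquad\sum_{y\notin B_t}F(y)\le\frac{\bar w(t)}t-\alpha\le\frac C{\sqrt t}.
\]
Since $\eta(y)\ge\eta_\infty$ and $p(y)\le1/\beta$, it follows that
\begin{equation}\label{chi}
\eta_\infty\chi\le\min\big\{C,\ \eta_\infty|B_t|/\beta+C/\sqrt t\,\big\}\qquad\text{for all }t\ge1 .
\end{equation}
In particular $A$ is a.s.\ finite.

The measure $\pi^\beta_\infty$ satisfies the DLR equations. So by (M) its conditional law given $A$ dominates $\pi_A$. Conversely, given $A\cap B_t$, each $\pi^\beta_n$ is dominated by $\pi_{A\cap B_t}$. This passes to the limit $n\to\infty$, because the contact indicators converge under a monotone coupling. Letting $t\to\infty$ identifies the conditional law as $\pi_A$.

The DLR equations now give $\pi^\beta_\infty(A=A_0)=\beta^{|A_0|}z_{A_0}\,\pi^\beta_\infty(A=\varnothing)$. Here $z_{A_0}$ is the $\pi^0_\infty$-mean of a ratio of local partition functions, and does not depend on $\beta$. So $s$ is a ratio of two power series that converge on $[0,\beta_c)$. Termwise differentiation gives
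\[
\partial_\beta\log\pi^\beta_\infty(A=\varnothing)=-\chi,\qquad\partial_\beta s=\sum_{y\ne0}p(y)\big(\pi^\beta_\infty(S_0\mid\phi_y=0)-s\big).
\]
The reflection $x\mapsto y-x$ exchanges the two pinned sites. Hence $1-\beta\pi^\beta_\infty(S_0\mid\phi_y=0)=\eta(y)$, and
\begin{equation}\label{ode}
-\partial_\beta\eta_\infty=s+\sum_{y\ne0}p(y)\big(\eta_\infty-\eta(y)\big)=\alpha+\eta_\infty\chi .
\end{equation}

We claim that $\eta_\infty(\beta_c-)=0$. Otherwise \eqref{lip} gives $\eta_\infty\ge c$ on $[0,\beta']$ for some $\beta'>\beta_c$. On this interval, \eqref{force} and \eqref{hw} give
\[
\partial_\beta\log Z^\beta_{\Lambda_L}=\sum_yp(y)\le C\sum_yF(y)\le CL\log L ,
\]
contrary to the definition of $\beta_c$. By \eqref{chi} we conclude that $\eta_\infty\chi\to0$ as $\beta\uparrow\beta_c$. Now \eqref{ode} gives the claims on $\eta_\infty$. Then $\chi=o(1/(\beta_c-\beta))$, which gives the claim on $\pi^\beta_\infty(A=\varnothing)$.
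\end{proof}

\begin{theorem}\label{theta}
Uniformly in $\beta\in[0,\beta_c]$, Condition~\ref{cond} holds and
\begin{equation}\label{etan}
\max\{\eta_\infty(\beta),\,n^{-1-o(1)}\}\le\eta_n(\beta)\le\eta_\infty(\beta)+n^{-1+o(1)} .
\end{equation}
Consequently $\eta_n(\beta_c)=n^{-1+o(1)}$ and $K_n(\beta_c)=(\alpha^{-1}+o(1))\log n$. For $\beta<\beta_c$ we have $K_n(\beta)\to K_\infty(\beta)<\infty$, and $K_\infty(\beta)\sim\alpha^{-1}\log(1/(\beta_c-\beta))$ as $\beta\uparrow\beta_c$.
\end{theorem}

\begin{proof}
Let $\beta_c/2\le\beta\le\beta_c-n^{-2}$, and choose $k=2^ik_0$ with $n\le k-1\le3n$. The conditional means of $S_0$ and $Y_k^2$ given $A$ decrease in $A$. They are thus increasing functions of $\phi$, and positively correlated. All conditional covariances are nonnegative as well. By Propositions~\ref{cov} and~\ref{sumrule}, under $\pi^\beta_\infty$,
\[
\Cov(S_0,Y_k^2)\ge c\,\pi^\beta_\infty(A=\varnothing)\ge n^{-o(1)} .
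\]
On the other hand $\pi^\beta_\infty\preceq\pi^0_\infty$, so $Y_k^2\le k\ell_k$ with probability at least $1-k^{-50}$. By \eqref{oneside} in $B_{k-1}$, the same covariance is at most $k\ell_k\delta_{k-1}(\frac14)+k^{-10}$. Hence $\eta_n\ge4\beta\delta_{k-1}(\frac14)\ge n^{-1-o(1)}$. This extends to $\beta\in[\beta_c-n^{-2},\beta_c]$ by \eqref{lip}. For $\beta\le\beta_c/2$ we have $\eta_n\ge c$.

Thus $\eta_n\ge\max\{\alpha(\beta_c-\beta),n^{-1-o(1)}\}$, which gives Condition~\ref{cond}. Proposition~\ref{upper} now gives the upper bound in \eqref{etan}. Letting $\beta\uparrow\beta_c$ at fixed $n$ bounds $\eta_n(\beta_c)$. The statements on $K_n$ follow by integration, using Proposition~\ref{sumrule}.
\end{proof}

\subsection{Insensitivity to macroscopic perturbations}

From now on $N=e^{2\pi n}$. Let $\Lambda$ have diameter $O(N)$ and let $0\le h\le n^{1/4}N^{-2}$. Apply \eqref{hw} with $r\approx N/n$, together with \eqref{low}. This gives $u=m_N+O(\log n)$ at distance at least $cN$ from $\Lambda^c$. If $\zeta_y=\zeta(y/N)$ is a smooth cutoff supported in that region, then \eqref{force} yields
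\begin{equation}\label{tot}
\sum_y\zeta_yF(y)=\sum_y\zeta_yh_y-\sum_y\Delta\zeta_y\,(u(y)-m_N)=\sum_y\zeta_yh_y+O(\log n).
\end{equation}

\begin{proposition}\label{slow}
Fix $C_1$. Uniformly in $\beta\le\beta_c$, $B_{n-C_1}\subset\Lambda\subset B_{n+C_1}$ and $0\le h\le n^{1/4}N^{-2}$,
\[
N^{-2}\sum_x\Cov_0(S_0,\phi_x)\le n^{-3/2+o(1)}\qquad\text{and}\qquad\eta(0)=\big(1+O(n^{-1/5})\big)\,\eta_n .
\]
\end{proposition}

\begin{proof}
The function $\Gamma(x)=\Cov_0(S_0,\phi_x)$ is nonnegative, bounded, and zero off $\Lambda$. By \eqref{kill} it is subharmonic away from $0$ and its neighbors. So $\bar\Gamma$ is convex on $[1,\infty)$ and vanishes beyond $n+C_1+1$. By Lemma~\ref{resp}(b) and Proposition~\ref{upper}, $\bar\Gamma(n/2)\le n^{-1/2+o(1)}$. Hence
\[
\bar\Gamma(t)\le n^{-3/2+o(1)}(n+C_1+1-t)_+\qquad\text{for }t\ge n/2 .
\]
For large $|x|$ we have $\int\sigma_t(x)\,dt=\frac12\sum_{y\sim x}(\ka(y)-\ka(x))^2\asymp e^{-4\pi\ka(x)}$. Therefore
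\[
\sum_x\Gamma(x)\le C|B_{n/2+1}|+C\int_{n/2}^\infty e^{4\pi t}\bar\Gamma(t)\,dt ,
\]
which proves the first claim.

For the second claim let $h^*\equiv n^{1/4}N^{-2}$, and let $\eta^*_\pm$ be the value of $\eta(0)$ in $B_{n\pm C_1}$ with field $h^*$. Both $\eta(0)$ and $\eta_n$ lie in $[\eta_{n+C_1},\eta^*_-]$. Switching on $h^*$ gradually, the first claim gives $\eta^*_+\le\eta_{n+C_1}+n^{-5/4+o(1)}$. By \eqref{etan} it remains to bound $\eta^*_-/\eta^*_+$.

Consider $\Lambda'=B_{n-C_1-1}$ and $\Lambda''=B_{n+C_1+1}$ with field $h^*$, and a fixed nonzero cutoff $\zeta\ge0$ supported in $B_{n-C_1-2}$. For $y$ in its support we have $\Lambda'\subset y+B_{n-C_1}$ and $\Lambda''\supset y+B_{n+C_1}$. The monotonicity of $p$ and $\eta$ gives
\[
F_{\Lambda'}(y)\ge\frac{\eta^*_-}{\eta^*_+}\,F_{\Lambda''}(y).
\]
By \eqref{tot}, both $\sum\zeta F_{\Lambda'}$ and $\sum\zeta F_{\Lambda''}$ equal $\sum\zeta h^*+O(\log n)$, and $\sum\zeta h^*\asymp n^{1/4}$. Hence $\eta^*_-/\eta^*_+\le1+Cn^{-1/4}\log n$.
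\end{proof}

\section{Application to the wetting model in $(2+1)$ dimensions}\label{s6}

\begin{theorem}\label{main}
Let $D$ be a bounded Jordan domain and $0\le\beta\le\beta_c$. Put $n=(2\pi)^{-1}\log N$, and let $\eta_n$ and $K_n$ be given by \eqref{defK}. Under $\mu^\beta_{D_N}$, as $N\to\infty$:
\begin{enumerate}
\item[(i)] $\Phi^N=\phi_{\lfloor N\cdot\rfloor}-m_N+K_n(\beta)$ converges in law in $H^{-3}_{\rm loc}(D)$ to the Liouville field $\nu_D$ of \eqref{nu}.
\item[(ii)] For $x\in D$,
\begin{align*}
\mu^\beta_{D_N}(\phi_{\lfloor Nx\rfloor})&=m_N-K_n(\beta)+Q\log\CR(x,D)+c_0+o(1),\\
\mu^\beta_{D_N}(\phi_{\lfloor Nx\rfloor}=0)&=\frac{(4Q+o(1))\,\beta}{\eta_n(\beta)\,N^2\CR(x,D)^2}.
\end{align*}
\item[(iii)] If $\beta<\beta_c$, then $K_n(\beta)$ converges and $\eta_n(\beta)\to\eta_\infty(\beta)>0$. At the critical point, $\eta_n(\beta_c)=(\log N)^{-1+o(1)}$ and
\[
m_N-K_n(\beta_c)=2\sqrt g\,\log N-\big(\tfrac54+o(1)\big)\sqrt g\,\log\log N .
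\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (iii) follows from Theorem~\ref{theta}, since $\alpha^{-1}=\frac12\sqrt g$.

Let $f,\xi\in C_c^\infty(D)$ be nonnegative with $\int\xi=1$. Write $\phi(\xi)=\langle\phi_{\lfloor N\cdot\rfloor},\xi\rangle=\sum_z\xi_z\phi_z$, and define the field $h$ by $\sum h_z\phi_z=\phi(f)$. Let $\nu^f_D$ be $\nu_D$ reweighted by $e^{-\langle\Phi,f\rangle}$. We show that
\begin{equation}\label{goal}
\mu^{\beta,h}_{D_N}(\phi(\xi))-m_N+K_n(\beta)\longrightarrow\nu^f_D(\langle\Phi,\xi\rangle).
\end{equation}
For $\beta=0$ this follows from Theorem~\ref{liou} and the Gaussian tails in its proof. Proposition~\ref{slow} and Condition~\ref{cond} give $K_{n+C}-K_n\to0$. So \eqref{low} proves the lower bound in \eqref{goal}.

\emph{Upper bound.} Take a Jordan domain $D'\Supset D$ and $\zeta\in C_c^\infty(D')$ with $0\le\zeta\le1$ and $\zeta=1$ near $\overline D$. The field $\tilde h_y=|\Delta\zeta_y|$ is $O(N^{-2})$ and vanishes on $D_N$. For $b\in[0,\beta]$ and $0\le\lambda\le C\log n$ put
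\[
\mathcal U(b,\lambda)=\mu^{b,\,h+\lambda\tilde h}_{D'_N}(\phi(\xi)).
\]
The quantities below refer to this measure, and $\mathcal U_y$ is the mean of $\phi(\xi)$ after pinning $y$. Put $\bar\eta(b)=(1+Cn^{-1/5})\eta_n(b)$. By Proposition~\ref{slow}, for $y$ in the support of $\zeta$,
\[
\eta(y)\le\bar\eta(b),\qquad\Cov_y(S_y,\phi(\xi))\le n^{-3/2+o(1)} .
\]
By \eqref{tot} and \eqref{etan}, $\sum_y\zeta_yp(y)\le n^{1+o(1)}$. Now \eqref{dbeta} and the definition of $\kappa$ give
\[
-\bar\eta\,\partial_b\,\mathcal U\ge\sum_y\zeta_yF(y)(\mathcal U-\mathcal U_y)\ge\sum_{y,z}\zeta_y\xi_z\kappa(y,z)-n^{-1/2+o(1)} .
\]
By \eqref{kill} and summation by parts,
\[
\sum_{y,z}\zeta_y\xi_z\kappa(y,z)=\sum_z\xi_z\big(1-bp(z)\big)+\sum_{y,z}\Delta\zeta_y\,\xi_z\Sigma(y,z)\ge1-N^{-2}n^{1+o(1)}+\partial_\lambda\mathcal U .
\]
Along the curve $\lambda(b)=\int_0^bdb'/\bar\eta(b')\le C\log n$ we therefore have
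\[
\frac d{db}\,\mathcal U(b,\lambda(b))=\partial_b\,\mathcal U+\frac{\partial_\lambda\mathcal U}{\bar\eta}\le-\frac{1-n^{-1/2+o(1)}}{\bar\eta(b)} .
\]
Integrate, and use $K_n\le C\log n$. Since $\tilde h=0$ on $D_N$, (M) gives
\[
\mu^{\beta,h}_{D_N}(\phi(\xi))\le\mathcal U(\beta,\lambda(\beta))\le\mathcal U(0,0)-K_n(\beta)+o(1).
\]
The upper limit in \eqref{goal} is thus at most $\nu^f_{D'}(\langle\Phi,\xi\rangle)$. As $D'$ decreases to $\overline D$, this converges to $\nu^f_D(\langle\Phi,\xi\rangle)$, by conformal covariance and the uniform Gaussian tails. This proves \eqref{goal}.

\emph{Proof of (ii).} Take Jordan domains $D^-\Subset D\Subset D^+$ containing $x$. If $y$ is close to $z=\lfloor Nx\rfloor$ on the scale $N$, then translation and monotonicity in the domain give
\[
u_{D^-_N}(y)\le u_{D_N}(z)\le u_{D^+_N}(y),\qquad F_{D^+_N}(y)\le F_{D_N}(z)\le F_{D^-_N}(y).
\]
Average the first chain over $y$ and use \eqref{goal} with $f=0$. Then let the averaging window shrink and $D^\pm\to D$. This proves the formula for the mean, locally uniformly in $x$. Hence $N^2F=-N^2\Delta u$ converges as a distribution to $-Q\Delta\log\CR=4Q\CR^{-2}$. The second chain turns this into pointwise convergence. Finally $\mu(\phi_z=0)=\beta F(z)/\eta(z)$, and $\eta(z)\sim\eta_n$ by Proposition~\ref{slow}.

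\emph{Proof of (i).} The means of $\Phi^N$ are locally bounded and $0\le\Sigma\le G_{D_N}$. So the laws are tight. For $f\ge0$,
\[
\log\mu^\beta_{D_N}\big(e^{-\langle\Phi^N,f\rangle}\big)=-\int_0^1\mu^{\beta,vh}_{D_N}(\langle\Phi^N,f\rangle)\,dv .
\]
The integrand is monotone in $v$. By \eqref{goal} the integral therefore converges to the corresponding expression for $\nu_D$. The same statement for $2f$ gives uniform integrability. So every limit point has the same Laplace transform as $\nu_D$ on nonnegative test functions, and hence equals $\nu_D$.
\end{proof}

\begin{corollary}\label{occ}
Let $0<\beta\le\beta_c$ and $x\in D$. Let $(\phi_t)_{t\ge0}$ be the process of \cite{FGV} that solves \eqref{sde} in $D_N$. For quasi every starting point, almost surely,
\[
\lim_{t\to\infty}\frac1t\int_0^t\one_{\{\phi_s(\lfloor Nx\rfloor)=0\}}\,ds=\frac{(4Q+o(1))\,\beta}{\eta_n(\beta)\,N^2\CR(x,D)^2},
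\]
where $o(1)$ is deterministic and refers to $N\to\infty$. The right-hand side is of order $N^{-2}$ for $\beta<\beta_c$, and equals $N^{-2}(\log N)^{1+o(1)}$ for $\beta=\beta_c$.
\end{corollary}

\begin{proof}
The ergodic theorem of \cite[Sect.~5]{FGV} applies to the positive density $e^{-H}$. It identifies the limit with $\mu^\beta_{D_N}(\phi_{\lfloor Nx\rfloor}=0)$. Now use Theorem~\ref{main}.
\end{proof}

\begin{remark}
The centering $m_N-K_n(\beta_c)$ in Theorem~\ref{main} is exact up to $o(1)$, but we have evaluated it only up to $o(\log\log N)$. We expect that $\eta_n(\beta_c)\asymp1/n$, which would reduce the error to $O(1)$. This is not proved here.
\end{remark}

\end{document}
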